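# Morse Groups in Loop Spaces of Symmetric and Spherical Varieties

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

### 1.1 From Nilcones to Loop Spaces

Let $G$ be a connected complex reductive group, $X$ a smooth affine spherical $G$-variety, and $X^\bullet$ its open $G$-orbit. Put $F=\mathbb C((t))$ and $O=\mathbb C[[t]]$. The closures of the $G(O)$-orbits in the loop space $X^\bullet(F)$ have finite-dimensional transversal singularities. Sheaves constructible along these orbits are the subject of relative Satake theory ([GN], [BZSV]). In this paper we compute their Morse groups and characteristic cycles.

Grinberg [Gr] computed the Morse groups of the nearby cycles along the nilcones of $\mathfrak{sl}_n$, $\mathfrak{sl}_n/\mathfrak{so}_n$ and $\mathfrak{sl}_{2n}/\mathfrak{sp}_{2n}$, and raised the problem for other symmetric spaces. His method needs a normal form for generic conormal vectors, which fails for the other classical nilcones [Gr, Remark 3.4]. The map $M\mapsto t-M$ exhibits his three nilcones as slices in the loop spaces of $GL_n$, $GL_n/O_n$ and $GL_{2n}/Sp_{2n}$. Our starting point is that in loop spaces the normal form survives for every $X$.

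The main result, Theorem 1.1, says that the characteristic cycle of a sheaf is its Radon transform divided by a fixed series. For every symmetric variety, this gives a closed formula for all local Euler obstructions (Theorem 1.3). We do not treat the nilcones of the remaining symmetric spaces, and we do not identify the monodromy actions.

The closest earlier result is that of Evens and Mirković [EM], which covers the case where $X$ is a group. It was extended to the double affine Grassmannian in [FK]. In both papers a torus action forces the Euler obstructions to vanish. For general $X$ there is no such action, and they do not vanish. Slices in loop spaces of symmetric varieties are studied in [CY].

We borrow the local models from [GN] and [SW], the twisted flats from Knop [Kn], and the compactification from Drinfeld (see [BG]). The idea of reading weight spaces as vanishing cycles on a space of divisors comes from [BFS].

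### 1.2 Local Models and the Radon Transform

Let $X^\circ$ be the open orbit of a Borel subgroup, and let $P=LU$ be its stabilizer. There are a point $x_0$ and a torus quotient $A=L/L_0$ such that each $x\in X^\circ$ is uniquely $u\,c\,x_0$, with $u\in U$ and $c=c(x)\in A$. Put $\Lambda=X_*(A)$, and let $W$ be the little Weyl group. Let $\delta$ be the sum of the roots of $U$; we pair it with $\Lambda$ using the lift to the center of $L$ fixed in Section 2.1.

Let $\chi_1,\dots,\chi_m$ generate the monoid of highest weights of $\mathbb C[X]$. The simple submodule $V_\chi\subset \mathbb C[X]$ has the highest weight vector $p_\chi(x)=\chi(c(x))^{-1}$. The *type* $\lambda\in\Lambda$ of a loop $x\in X^\bullet(F)$ is defined by requiring $\langle\chi,\lambda\rangle$ to be the largest pole order at $x$ of a function in $V_\chi$. The type determines the $G(O)$-orbit, and the types form a fundamental domain $\Lambda^+$ for $W$. Write $\nu^+$ for the element of $W\nu\cap\Lambda^+$. We call $X$ *wavefront* if every element of $\Lambda^+$ lifts to a dominant rational coweight of $G$. All symmetric varieties are wavefront.

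Embed $X$ in a $G$-module, and fix a large integer $N$. For $\nu\in\Lambda$, let $Y^\nu$ be the affine variety of morphisms $y:\mathbb C^*\to X$ with a pole of order at most $N$ at $0$, such that
$$y=u\,c\,x_0,\qquad u=1+O(t^{-1}),\quad t^{-\nu}c=1+O(t^{-1})\qquad (t\to\infty). \tag{1}$$
It is stratified by the type at $t=0$. The Laurent polynomials $p_{\chi_i}(y)$ have fixed leading terms at $\infty$, and together they define a map $\pi:Y^\nu\to D$ to an affine space. The origin of $D$ is the point $c=t^\nu$. We write $S^\nu=\pi^{-1}(0)$.

By Proposition 3.3, the singularity transversal to the stratum of type $\mu$ does not depend on $\nu$. So there is a well defined number $\mathrm{Eu}_\lambda(\mu)$, the local Euler obstruction of the closure of the stratum $\lambda$ along the stratum $\mu$.

A function on $\Lambda^+$, or a series $\sum r_\nu e^\nu$, is *bounded* if all the $\chi_i$ are bounded above on its support. Bounded series form a ring. By triangularity, every bounded function is uniquely a locally finite sum
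$$f=\sum n_\lambda(f)\,\mathrm{Eu}_\lambda .$$
If $f$ is the stalk Euler characteristic of a perverse sheaf, then $|n_\lambda(f)|$ is the dimension of its Morse group along the stratum $\lambda$. This is also the multiplicity of that stratum in the characteristic cycle.

Define the *Radon transform* by integration against the Euler characteristic:
$$Rf=\sum_{\nu\in\Lambda}\Big(\int_{S^\nu}f\,d\chi\Big)e^\nu,\qquad Z=R(1_{X(O)}).$$
The series $Z$ is invertible (Section 2.1). It is the Euler characteristic analog of the local $L$-factors of [Sa] and [SW].

### 1.3 Statement of Results

Put $d(\nu)=\langle\delta,\nu^+-\nu\rangle$. This is a non-negative integer by Lemma 3.2. For $\lambda\in\Lambda^+$, put
$$m_\lambda=\sum_{\nu\in W\lambda}(-1)^{d(\nu)}e^\nu .$$

**Theorem 1.1.** *Let $X$ be any smooth affine spherical variety.*

**(i)** *We have $R(\mathrm{Eu}_\lambda)=Z\,m_\lambda$. Hence, for every bounded $f$,*
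$$Rf/Z=\sum_{\lambda\in\Lambda^+} n_\lambda(f)\,m_\lambda ,$$
*and $n_\lambda(f)$ is the coefficient of $e^\lambda$ in $Rf/Z$.*

**(ii)** *If $X$ is wavefront, then $\mathrm{Eu}_\lambda(\mu)$ is the coefficient of $e^\mu$ in $Z\,m_\lambda$.*

Lemma 5.1 expresses each coefficient of $Rf$, and so of $Z$, as an integral over a subgroup of $U$.

Theorem 1.1 follows from a statement about sheaves. Choose generic real numbers $a_i>0$, and define a linear function on $D$ by
$$\xi=\sum_i a_i\cdot(\text{sum of the zeros of }p_{\chi_i}(y)\text{ in }\mathbb C^*).$$

**Theorem 1.2.** *Let $\mathcal F$ be a complex on $Y^\nu$, constructible with respect to the stratification by type. The stalk at the origin of the vanishing cycles $\phi_\xi(\pi_!\mathcal F)$ is the Morse group of $\mathcal F$ along the stratum $\nu^+$, shifted by $[-d(\nu)]$.*

Now let $X=G/K$ be the symmetric variety of an involution $\theta$. Take a $\theta$-stable maximal torus $T\subset L$ containing a maximal $\theta$-split torus. A root $\beta$ is *real* if $\theta\beta=-\beta$. For a positive real root, put $\beta^*=\beta^\vee/2\in\Lambda$, and let $h(\beta)$ be the height of $\beta^\vee$ in the system of real coroots.

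**Theorem 1.3.** *For every symmetric variety,*
$$Z=\prod_{\beta>0\ \mathrm{real}}\frac{1-(-1)^{h(\beta)}e^{-\beta^*}}{1+(-1)^{h(\beta)}e^{-\beta^*}} ,$$
*and $\mathrm{Eu}_\lambda(\mu)$ is the coefficient of $e^\mu$ in $Z\,m_\lambda$.*

A group has no real roots, so in that case $Z=1$ and we recover the vanishing theorem of [EM] for the affine Grassmannian. For $GL_3/O_3$, the formula gives $2$ and $0$ for the Euler obstruction of the nilcone at the subregular orbit and at the origin.

The last theorem concerns two operations on functions. For an irreducible representation $V$ of the dual group, let $T_V$ be convolution with the stalk Euler characteristic of its Satake sheaf. For a coweight $\kappa$ of $G$, let $\bar\kappa$ be its image in $\Lambda$.

Next, fix distinct $z_1,\dots,z_n\in\mathbb C$. Consider the family, with parameter $\tau$, of rational maps satisfying (1) with bounded poles at the points $\tau z_i$. Given bounded functions $f_i$, form the function $\prod_i f_i(\text{type at }\tau z_i)$ for $\tau\ne0$. Let $f_1*\dots*f_n$ denote its nearby cycles at $\tau=0$.

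**Theorem 1.4.** **(i)** *For any $X$, we have*
$$n_\lambda(T_V1_{X(O)})=\pm\sum_{\bar\kappa=\lambda}\dim V(\kappa).$$

**(ii)** *If $X$ is wavefront, then $f_1*\dots*f_n$ depends only on the type, and*
$$R(f_1*\dots*f_n)/Z=\prod_i (Rf_i/Z).$$

Take $X=GL_n/O_n$, and let each $f_i$ be the indicator function of the type $(1,0,\dots,0)$. For $\nu=(1,\dots,1)$, the polynomial loops are the matrices $t-M$ with $M$ symmetric, and the family is the one studied in [Gr]. Part (ii) gives $(\sum\pm e^{\epsilon_i})^n$, whose coefficients are, up to sign, the multinomial ranks of [Gr, Lemma 4.3]. Thus part (ii) extends that computation to all symmetric varieties.

The four theorems are proved in Section 5.

## 2 Geometric Preliminaries

This section collects the standard facts that we use and sets up an analytic description of the local models.

### 2.1 Spherical Varieties

Fix a maximal torus $T$ of $L$ inside the Borel subgroup. Fix also an invariant non-degenerate form on $\mathfrak g$ that is rational and positive on coweights. We identify $\mathfrak g^*$ with $\mathfrak g$. We identify $\mathrm{Lie}\,A$ and its dual with $\mathfrak a=\mathfrak l\cap\mathfrak l_0^\perp$, which is central in $\mathfrak l$. The torus $\tilde A\subset L$ with Lie algebra $\mathfrak a$ is isogenous to $A$. Put $Q=U\tilde A$ and $\mathfrak q=\mathfrak u\oplus\mathfrak a$.

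For $a\in\mathfrak a$, let $\psi_a=\langle a,c^{-1}dc\rangle$, a $P$-invariant $1$-form on $X^\circ$. We use the following results.

1. The decomposition $X^\circ=U\times Ax_0$, where the stabilizer $L_0$ of $x_0$ in $P$ contains $[L,L]$ ([BLV], [Kn, §2]).
2. The classification of the $G(O)$-orbits in $X^\bullet(F)$ by their types ([LV], [GN]). The set $\Lambda^+$ consists of the lattice points of a Weyl chamber for $W$ ([Br], [Kn, §7]).
3. Each $w\in W$ has a representative $\dot w\in N_G(T)$ preserving $\mathfrak a$. For generic $a$, the covectors $\psi_a(x_0)$ and $\psi_{wa}(x_0)$ are $G$-conjugate in $T^*X$ ([Kn, §3]).

The set $X^\circ$ is the complement of the zeros of $\prod p_{\chi_i}$. Hence $P$ is the stabilizer of the line through this function, and $\sum\chi_i$ is positive on the coroots of $U$.

The $\chi_i$ span $\mathfrak a$. Put
$$C=\{\kappa\in\Lambda:\langle\chi_i,\kappa\rangle\ge0\text{ for all }i\}.$$
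If $x\in X^\circ(F)$ has type $\lambda$, then $\lambda-\operatorname{ord}c(x)\in C$. So $Rf$ is bounded, and $Z$ is supported on $-C$. A loop in $S^0\cap X(O)$ is regular with values in $X^\circ$, so it is the constant loop $x_0$. Thus $Z$ has constant term $1$ and is invertible.

### 2.2 Vanishing Cycles

We normalize $\phi_\xi(\mathcal F)_y$ as the cohomology of a small ball around $y$ relative to the Milnor fiber. We use the same symbol for the induced operation on constructible functions.

Suppose that $\xi$ has a non-degenerate critical point $y$ on a stratum of dimension $d$. Suppose also that $d_y\xi$ is *generic*, that is, not a limit of conormals to other strata. Then $\phi_\xi(\mathcal F)_y$ is the Morse group shifted by $[-d]$ (see [GM]). Moreover, the value $\phi_\xi(\mathrm{Eu})(y)$ is $(-1)^d$ for the closure of that stratum, and $0$ for the closure of any other stratum (see [Gi]).

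**Lemma 2.1.** *Let $Y$ be a stratified Zariski open subset of a variety $\bar Y$, and let $\mathcal F$ be a constructible complex on $Y$, extended by zero. Let $\Phi_s$ be a holomorphic family of maps from a neighborhood of $y\in\bar Y$ to $\bar Y$, with $\Phi_0=\mathrm{id}$, taking each stratum of $Y$ into itself. If $\frac{d}{ds}\xi(\Phi_sy)\ne0$ at $s=0$, then $\phi_\xi(\mathcal F)_y=0$.*

**Proof:** The $\Phi_s$ are local automorphisms. They preserve the closures of the strata, and their inverses preserve $\bar Y\setminus Y$. So the vector field $v=\partial_s\Phi_s|_{s=0}$ is tangent to all these subvarieties. The flow of $v/v(\xi)$ trivializes $\xi$ near $y$, compatibly with the strata. □

### 2.3 Analytic Loops

Let $\Delta\subset\mathbb C$ be a finite union of disjoint closed discs. Let $\mathcal A$ be the algebra of functions on $\partial\Delta$ with absolutely convergent Fourier series. Let $\mathcal A_+\subset\mathcal A$ consist of the functions extending holomorphically to $\Delta$. Then $\mathcal L=X(\mathcal A)$ is a Banach manifold with an action of $G(\mathcal A_+)$.

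Let $\mathcal Y^\nu\subset X^\circ(\mathcal A)$ be the submanifold of loops that extend holomorphically to a map $\mathbb C\setminus\Delta\to X^\circ$ satisfying (1). By Birkhoff factorization in $A$ and in $U$, the action map
$$Q(\mathcal A_+)\times\coprod_\nu\mathcal Y^\nu\longrightarrow X^\circ(\mathcal A)$$
is surjective and is a local isomorphism. We write $\rho$ for the second component of a local inverse.

Call a loop *meromorphic* if it extends to $\Delta$ with at most a pole of order $N$ at $0$. Suppose $0$ is an interior point of $\Delta$. Then the meromorphic loops in $\mathcal Y^\nu$ form the open subset of $Y^\nu$ on which the zeros of the $p_{\chi_i}(y)$ lie inside $\Delta$. Both $\rho$ and $G(\mathcal A_+)$ preserve meromorphy and type.

Define $b_a:X^\circ\to\mathfrak g$ by $\langle b_a(x),\zeta\rangle=\psi_a(\zeta x)$. This map is $P$-equivariant and takes values in $a+\mathfrak u$.

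For $a=\sum a_i\chi_i$, the function $\xi$ extends to the $Q(\mathcal A_+)$-invariant function $-\frac1{2\pi i}\oint t\,y^*\psi_a$ on $X^\circ(\mathcal A)$. Integration by parts gives
$$d\xi(\zeta y)=\frac1{2\pi i}\oint\langle b_a(y),\zeta\rangle\,dt,\qquad\zeta\in\mathfrak g(\mathcal A). \tag{2}$$

## 3 Twisted Flats and Normal Slices

Here we establish the normal form mentioned in Section 1.1 and use it to compare the local models. Call $a\in\mathfrak a$ *regular* if no root of $U$ vanishes on it. The centralizer of such an element is $L$.

**Lemma 3.1.** **(i)** *For regular $a$, there is a unique $x_a\in Ux_0$ with $b_a(x_a)=a$. It depends algebraically on $a$, and its stabilizer in $L$ is $L_0$. The solutions of $b_a(x)=a$ form the orbit $Ax_a$.*

**(ii)** *If $x\in X^\circ$, and $a\in\mathfrak l$ is orthogonal to the stabilizer $\mathfrak g_x$, then $a\in\mathfrak a$ and $b_a(x)=a$.*

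**(iii)** *There is a dense open set $\mathfrak a^0$ of regular elements, and there are morphisms $c_w:\mathfrak a^0\to A$, such that $\dot w\,x_a=c_w(a)\,x_{wa}$ for all $w\in W$.*

**Proof:** Part (i) holds because $U$ acts simply transitively on $a+\mathfrak u$.

In (ii), the element $a$ defines a covector at $x$ which kills $\mathfrak ux$. This covector is $\psi_{a'}(x)$ for some $a'\in\mathfrak a$. Then $a=b_{a'}(x)\in a'+\mathfrak u$, so $a=a'$.

For (iii), let $a$ be generic. By fact 3 of Section 2.1, some $g\in G$ takes $\psi_a(x_a)$ to $\psi_{wa}(x_{wa})$. Then $\mathrm{Ad}(g)a=wa$, so $g\in\dot wL$. Hence $\dot wLx_a=Lx_{wa}$, and we set $c_w(a)=c(\dot wx_a)$. □

In particular, $\dot w$ normalizes $L_0$ and acts on $A$.

**Lemma 3.2.** *Let $a(t)\in\mathfrak a(O)$, with $a(0)\in\mathfrak a^0$. Then $x=t^\nu x_{a(t)}$ has type $\nu^+$. If $a(t)=a$ is constant, then*
$$\mathfrak g(O)x\cap\mathfrak a(F)x=\mathfrak a(O)x,\qquad \dim\ \mathfrak g(O)x/\mathfrak q(O)x=d(\nu).$$

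**Proof:** First let $\nu\in\Lambda^+$. In this case we only need $a(0)$ to be regular. A generic $G$-translate $y$ of a loop of type $\nu$ has $\operatorname{ord}c(y)=\nu$. Then $p_\chi$ has the largest pole at $y$ among the functions in $V_\chi$. Its logarithmic derivatives along $\mathfrak g$ are therefore regular at $y$. By linearity,
$$b_{a'}(y)\in\mathfrak g(O)\quad\text{for all }a'\in\mathfrak a(O). \tag{3}$$
The group $U(O)$ is transitive on $a(t)+\mathfrak u(O)$. By Lemma 3.1(i), it follows that $y\in Q(O)x$. So $x$ has type $\nu$, and (3) holds for $x$.

Let $a$ be constant. For $\zeta\in\mathfrak g$, write $\zeta x=(\upsilon+\alpha)x$, with $\upsilon\in\mathfrak u(F)$ and $\alpha\in\mathfrak a(F)$. Pairing with the forms $\psi_{a'}$ shows that $\alpha\in\mathfrak a(O)$. The derivative of $b_a$ along $\zeta x$ is $[\upsilon,a]$. It lies in $\mathfrak g(O)$, because (3) holds at $\exp(s\zeta)x$ for small $s$. Hence $\upsilon\in\mathfrak u(O)$. Thus $\mathfrak g(O)x=\mathfrak q(O)x$, which proves both equalities.

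For general $\nu$, choose $w$ with $w\nu=\nu^+$. By Lemma 3.1(iii), the loop $\dot wx$ is an $\tilde A(O)$-translate of $t^{\nu^+}x_{wa(t)}$. This gives the type and the first equality.

It also gives $\mathfrak g(O)x=\mathfrak q'(O)x$, where $\mathfrak q'=\mathrm{Ad}(\dot w^{-1})\mathfrak q$. Both $\mathfrak q$ and $\mathfrak q'$ trivialize $TX$ along $Ax_a$. The torus $\tilde A$ acts on their determinants by $\delta$ and $w^{-1}\delta$. So the index of $\mathfrak q(O)x$ in $\mathfrak q'(O)x$ is $\langle w^{-1}\delta-\delta,\nu\rangle=d(\nu)$. □

From now on, fix $a=\sum a_i\chi_i\in\mathfrak a^0$ with all $a_i>0$. Then $a$ is positive on $C\setminus\{0\}$ and on the coroots of $U$. Let $y_\nu\in S^\nu$ be the unique point of $S^\nu$ that is $U(\mathbb C[t])$-conjugate to $t^\nu x_a$. It has type $\nu^+$.

**Proposition 3.3.** *Let $y\in Y^\nu$ have type $\mu$. Then the analytic germ $(Y^\nu,y)$ is isomorphic to $(Y^\mu,y_\mu)\times(\mathbb C^k,0)$, compatibly with types. The point $y_\mu$ is isolated in its stratum. For $y=y_\nu$, we have $k=d(\nu)$.*

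**Proof:** By Artin approximation, $y=gy_\mu$ for a convergent $g\in G(O)$. Let $\Delta_0$ be a small disc around $0$ on which $g$ converges. Let $\Delta_1,\dots,\Delta_r$ be small discs around the zeros of the $p_{\chi_i}(y)$ in $\mathbb C^*$.

For $\Delta=\bigcup\Delta_i$, both $\mathcal L$ and $Q(\mathcal A_+)$ are products over the discs. So $\rho$ identifies the germ of $\mathcal Y^\nu$ at $y$ with a product of germs of the manifolds $\mathcal Y$ for the separate discs.

For $i\ge1$, we may assume that $y(\Delta_i)$ lies in a coordinate chart of $X$. The holomorphic loops then form a $Q(\mathcal A_+)$-stable submanifold of $\mathcal L$. So these discs contribute smooth factors.

On $\Delta_0$, choose a finite-dimensional $\mathfrak m\subset\mathfrak g[t]$ such that
$$\mathfrak g(\mathcal A_+)y=\mathfrak q(\mathcal A_+)y\oplus\mathfrak my,$$
with $\mathfrak m\to\mathfrak my$ injective. Since $d(\mu)=0$, the tangent space to $\mathcal Y^\mu$ at $y_\mu$ is complementary to $\mathfrak g(\mathcal A_+)y_\mu$. By the inverse function theorem,
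$$(\zeta,\sigma)\longmapsto\rho(\exp(\zeta)\,g\,\sigma)$$
is a local isomorphism from $\mathfrak m\times\mathcal Y^\mu$ to the factor for $\Delta_0$. It preserves meromorphy and type.

A point of $Y^\mu$ of type $\mu$ has $\operatorname{ord}_0c=\mu$, because $\operatorname{ord}_0c$ lies in both $\mu+C$ and $\mu-C$. So it belongs to $S^\mu$ and satisfies (3). By Lemma 3.1(i), it equals $y_\mu$. Finally, for $y=y_\nu$ there is only one disc, and $\dim\mathfrak m=d(\nu)$. □

Thus the strata are smooth and the stratification is locally analytically trivial. In particular, it is a Whitney stratification.

## 4 Locating the Critical Points

We prove that $y_\nu$ is the only point over the origin of $D$ that contributes to the vanishing cycles of $\xi$, even after compactifying $\pi$. In this section $Y=Y^\nu$, the set $\Delta$ is the unit disc, and $\mathcal F$ is as in Theorem 1.2.

**Lemma 4.1.** **(i)** *If $y\in S^\nu$ and $y\ne y_\nu$, then $\phi_\xi(\mathcal F)_y=0$.*

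**(ii)** *The restriction of $\xi$ to the stratum through $y_\nu$ has a non-degenerate critical point at $y_\nu$.*

**Proof:** For $y\in S^\nu$, Lemma 3.1(i) shows that $b_a(y)\in\mathfrak g(O)$ if and only if $y=y_\nu$. If $y\neq y_\nu$, then (2) provides $\zeta\in\mathfrak g[t]$ with $d\xi(\zeta y)\ne0$. Applying Lemma 2.1 to $\Phi_s=\rho\circ\exp(s\zeta)$ proves (i).

By (2), the point $y_\nu$ is critical on its stratum. We may compute the Hessian at $x=t^\nu x_a$, as a form on $\mathfrak g(O)x/\mathfrak q(O)x$. Write $\zeta x=(\upsilon+\alpha)x$ as before. The Hessian is
$$(\zeta,\zeta')\longmapsto\operatorname{Res}\,\langle[\upsilon,a],\zeta'\rangle\,dt .$$
If $\zeta$ is in its kernel, then $\upsilon\in\mathfrak u(O)$. Then $\alpha\in\mathfrak a(O)$ by Lemma 3.2. So $\zeta x\in\mathfrak q(O)x$. □

**Lemma 4.2.** *The covector $d\xi$ at $y_\nu$ is generic.*

**Proof:** Embed $Y$ in an affine space, using $\xi$ and Laurent coefficients as coordinates. These extend holomorphically to $\mathcal Y^\nu$. If the lemma fails, there are points $y_j\to y_\nu$ of some type $\lambda\ne\nu^+$, and linear forms $\ell_j\to\xi$, with $\ell_j$ critical at $y_j$ on its stratum.

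Put $h_j=\ell_j\circ\rho$. At $y_j$, the differential $dh_j$ kills the velocity of every holomorphic family of meromorphic loops of type $\lambda$. In particular it kills
$$\mathfrak g[t]\,y_j\qquad\text{and}\qquad\vartheta(t)\,\dot y_j\quad(\vartheta\in t\,\mathbb C[t]),$$
where the dot denotes $d/dt$. The second kind of vector comes from reparametrizations fixing $0$.

Define $b_j(t)=\sum_{k\ge0}b_{jk}t^k$ by
$$\langle b_{jk},\zeta\rangle=dh_j(t^{-k-1}\zeta y_j),\qquad\zeta\in\mathfrak g.$$
The differentials $dh_j$ converge in norm to $d\xi$. By (2), the $b_j$ are holomorphic for $|t|<1$, and converge to $b_a(y_\nu)$ uniformly on smaller discs. For rational $\zeta(t)$ with all finite poles in $|t|<1/2$, we have
$$dh_j(\zeta y_j)=\frac1{2\pi i}\oint_{|t|=1/2}\langle b_j,\zeta\rangle\,dt. \tag{4}$$

We draw two conclusions for large $j$. First apply (4) to $t^k\zeta$, where $k\in\mathbb Z$ and $\zeta\in\mathfrak g[t]$ satisfies $\zeta y_j=0$. This shows that $b_j(t)$ is orthogonal to the stabilizer of $y_j(t)$ for almost all $t$.

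Next write $\dot y_j=\zeta_jy_j$, with $\zeta_j\in\mathfrak q(\mathbb C(t))$. Apply (4) to $\vartheta\zeta_j$, for all polynomials $\vartheta$ divisible by a high power of $t$. This shows that $\langle b_j,\zeta_j\rangle$ has no poles in $0<|t|\le1/2$.

The function $b_a(y_\nu)$ is $U(\mathbb C[t])$-conjugate to $a$. The adjoint action map
$$\exp(\mathfrak u\oplus\mathfrak u^-)\times\mathfrak l\longrightarrow\mathfrak g$$
is a local isomorphism at $(1,a)$. So there are holomorphic $G$-valued functions $g_j$ on $|t|\le1/2$ such that $a_j(t)=\mathrm{Ad}(g_j)b_j$ lies in $\mathfrak l$ and tends to $a$. We can choose them so that $g_jy_j\to t^\nu x_a$ on $|t|=1/2$.

By the first conclusion and Lemma 3.1, the function $a_j(t)$ lies in $\mathfrak a$, and
$$g_jy_j=c_j(t)\,x_{a_j(t)} .$$
Here $c_j$ is meromorphic, with winding number $\nu$ on $|t|=1/2$. Evaluating $\psi_{a_j(t)}$ on the velocity of this loop gives
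$$\langle a_j,c_j^{-1}\dot c_j\rangle=\langle b_j,\zeta_j\rangle+\langle a_j,\dot g_jg_j^{-1}\rangle .$$
By the second conclusion, the left side has no pole at any $z\ne0$. Its residue there is $\langle a_j(z),\operatorname{ord}_zc_j\rangle$. But $-\operatorname{ord}_zc_j\in C$, and the real part of $a_j(z)$ is positive on $C\setminus\{0\}$. Hence $\operatorname{ord}_zc_j=0$.

It follows that $\operatorname{ord}_0c_j=\nu$. By Lemma 3.2, the loop $y_j$ has type $\nu^+$, a contradiction. □

We now compactify $\pi$. For $p=(p_i)\in D$, put $r_p=t^M\prod p_i$, with $M$ so large that $r_p$ is always a polynomial divisible by $t$. Let $\mathrm{Gr}\to D$ be the Beilinson–Drinfeld Grassmannian, with fibers
$$G(\mathbb C[t,r_p^{-1}])/G(\mathbb C[t]).$$
It is ind-projective over $D$. Its open *big cell* consists of the classes that have a representative $\gamma$ with $\gamma(\infty)=1$. This representative is unique.

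The map $y=ucx_0\mapsto(\pi(y),[u^{-1}])$ identifies $Y$ with a closed subvariety of the big cell. Indeed, $c$ and $u$ are recovered algebraically from the image, and the conditions defining $Y$ are closed. Let $\bar Y$ be the closure of $Y$ in $\mathrm{Gr}$. Then $\bar\pi:\bar Y\to D$ is projective, and $Y$ is the intersection of $\bar Y$ with the big cell. Extend $\mathcal F$ by zero to $\bar Y$.

**Lemma 4.3.** *If $q_0\in\bar\pi^{-1}(0)\setminus Y$, then $\phi_\xi(\mathcal F)_{q_0}=0$.*

**Proof:** By the Iwasawa decomposition, $q_0=[g_0]$ for some $g_0\in P(\mathbb C[t^{\pm1}])$. Let its Levi component lie in $L(O)t^{-\kappa}L(O)$.

A point $q\in\bar Y$ near $q_0$ has a representative $g_q=g_0\gamma_q$, with $\gamma_q(\infty)=1$. It also has an $A$-valued function $c_q$, determined by $\bar\pi(q)$. Finitely many Laurent coefficients of $(c_q,\gamma_q)$ give a local embedding of $\bar Y$. If $q$ comes from $y=uc_qx_0\in Y$, then $g_q=u^{-1}k_q$ with $k_q\in G(\mathbb C[t])$.

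**Step 1.** We show that $\langle a,\kappa\rangle>0$. Let $v$ be a $U$-fixed vector in a $G$-module. For $q\in Y$, the function $g_q^{-1}v=k_q^{-1}v$ is polynomial. By continuity, so is $g_0^{-1}v$. Hence each conjugate of $\kappa$ under the Weyl group of $L$ pairs non-negatively with all dominant weights. So each is a non-negative combination of simple coroots, and $\langle a,\kappa\rangle\ge0$.

If equality holds, only simple coroots of $L$ occur in these combinations. The sum of the conjugates is then invariant and lies in the span of these coroots, so it is zero. This forces $\kappa=0$. But then $q_0$ is represented by an element of $U(F)$ and lies in the big cell, contrary to assumption.

**Step 2.** We construct a family $\Phi_s$ by translating $g_q$. For $(q,s)$ near $(q_0,0)$, the loop
$$g_q(t+s)\,g_q(t)^{-1}c_q(t)\,x_0$$
on $\partial\Delta$ is close to $t^\nu x_0$. Write it as $u'c_+c\,x_0$. Here $u'\in U(\mathcal A)$, the element $c_+\in\tilde A(\mathcal A_+)$ is close to $1$, and $c$ extends outside $\Delta$ and satisfies (1). Next take the Birkhoff factorization of the following loop, which is close to $1$:
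$$g_0^{-1}c_+^{-1}u'^{-1}g_q(t+s)=\gamma\,k,\qquad\gamma(\infty)=1,\quad k\in G(\mathcal A_+).$$
The pair $(c,\gamma)$ is holomorphic in $(q,s)$, and equals $(c_q,\gamma_q)$ at $s=0$.

Suppose $q$ comes from $y\in Y$. The loop $y'=k_q(t+s)k_q(t)^{-1}y(t)$ is meromorphic, of the same type as $y$. We have $y'=u(t+s)u'c_+c\,x_0$, so $(c,\gamma)$ are the coordinates of the point $\rho(y')\in Y$.

Since $Y$ is dense in $\bar Y$, the pair $(c,\gamma)$ defines a holomorphic map $\Phi_s$ into $\bar Y$ on a whole neighborhood of $q_0$. It takes each stratum of $Y$ into itself.

**Step 3.** At $q_0$ we have $c=(1+s/t)^{-\bar\kappa}\,t^\nu$. Therefore $\xi(\Phi_sq_0)=-s\langle a,\kappa\rangle$. By Step 1, Lemma 2.1 applies. □

## 5 Euler Calculus

With the critical points located, Theorem 1.2 is immediate. The other theorems follow by computing Euler integrals along $\pi$.

**Proof of Theorem 1.2:** Vanishing cycles commute with the proper map $\bar\pi$. So $\phi_\xi(\pi_!\mathcal F)_0$ is the cohomology of $\bar\pi^{-1}(0)$ with coefficients in $\phi_\xi\mathcal F$. By Lemmas 4.1(i) and 4.3,
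$$\phi_\xi(\pi_!\mathcal F)_0=\phi_\xi(\mathcal F)_{y_\nu}. \tag{5}$$
Now apply Section 2.2, using Proposition 3.3 and Lemmas 4.1(ii) and 4.2. □

We write $(\cdot)_\nu$ for the coefficient of $e^\nu$ in a series.

**Lemma 5.1.** *Let $\tilde\nu$ be a rational coweight of $T$ lifting $\nu$. Let $U_\nu\subset U$ be generated by the root subgroups for which $\langle\alpha,\tilde\nu\rangle$ is a negative integer. Then*
$$(Rf)_\nu=\int_{U_\nu}f(t^{\tilde\nu}n\,x_0)\,d\chi(n).$$
*If $\nu\in\Lambda^+$ and $\tilde\nu$ is dominant, then $(Rf)_\nu=f(\nu)$.*

**Proof:** Choose $k>0$ with $k\tilde\nu$ integral. Let $s\in\mathbb C^*$ act on $Y^\nu$ by
$$y(t)\longmapsto s^{-k\tilde\nu}y(s^kt). \tag{6}$$
This preserves types. It multiplies the coefficient of $t^{-j}e_\alpha$ in $\log u$ by $s^{-k(j+\langle\alpha,\tilde\nu\rangle)}$. So the fixed points in $S^\nu$ are the loops $t^{\tilde\nu}nx_0$ with $n\in U_\nu$. An Euler integral equals its restriction to the fixed points.

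If $\tilde\nu$ is dominant, there is only one fixed point. It is $y_\nu$, because the condition $b_a(y)\in\mathfrak g(O)$ is invariant under (6). □

**Lemma 5.2.** *We have $\phi_\xi(\pi_!f)(0)=(Rf/Z)_\nu$.*

**Proof:** Consider a point $c$ in the image of $\pi$. Let it have orders $-\kappa_1,\dots,-\kappa_k$ at distinct points $z_1,\dots,z_k\in\mathbb C^*$, with $\kappa_i\in C\setminus\{0\}$, and order zero elsewhere in $\mathbb C^*$. Its order at $0$ is then $\nu+\sum\kappa_i$.

By partial fractions, a rational $u$ with $u(\infty)=1$ is equivalent to the collection of its classes in $U(O_z)\backslash U(F_z)$, where $O_z\subset F_z$ are the completions at $z$. The regularity of $ucx_0$ is a local condition, and units of $A(O_z)$ lift to $\tilde A(O_z)$. So the fiber of $\pi$ is a product of local pieces, and
$$\pi_!f(c)=(Rf)_{\nu+\sum\kappa_i}\ \prod_iZ_{-\kappa_i}. \tag{7}$$

Rescaling the $z_i$ contracts $D$ to the origin, preserves $\pi_!f$, and rescales $\xi$. Hence
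$$\phi_\xi(\pi_!f)(0)=\pi_!f(0)-\int_{\xi=1}\pi_!f\,d\chi .$$

For fixed $\kappa_1,\dots,\kappa_k$, consider the space of distinct $z_i\in\mathbb C^*$ with $\sum\langle a,\kappa_i\rangle z_i=1$. All the coefficients $\langle a,\kappa_i\rangle$ are positive. So this hyperplane meets every nonzero flat of the arrangement $\{z_i=0,\ z_i=z_j\}$ in a nonempty affine space, and it misses the origin. The Möbius invariant of the arrangement is $(-1)^kk!$. By inclusion–exclusion, the space has Euler characteristic $(-1)^{k-1}k!$.

Summing (7) over the $\kappa_i$ and dividing by the $k!$ orderings, we get
$$\phi_\xi(\pi_!f)(0)=\Big(Rf\cdot\sum_{k\ge0}(1-Z)^k\Big)_\nu=(Rf/Z)_\nu .\qquad\square$$

**Proof of Theorem 1.1:** By (5) and Lemma 5.2, we have $(Rf/Z)_\nu=\phi_\xi f(y_\nu)$. Take $f=\mathrm{Eu}_\lambda$. By Section 2.2, the right side is $(-1)^{d(\nu)}$ if $\nu^+=\lambda$, and zero otherwise. This proves (i). Part (ii) follows from Lemma 5.1. □

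Define the *signed action* of $W$ by
$$w\cdot e^\nu=(-1)^{\langle\delta,\nu-w\nu\rangle}e^{w\nu}.$$
It is an action by ring automorphisms. By Theorem 1.1, the series $Rf/Z$ are exactly the bounded series invariant under it.

**Proof of Theorem 1.3:** In view of Theorem 1.1(ii), it remains to compute $Z$.

**Step 1.** We reduce to the case where all roots are real. The torus $T_0=(T\cap K)^\circ$ acts on each $S^\nu\cap X(O)$. Its centralizer $G'$ has the real roots as its root system. The orbit $G'x_0$ is a closed symmetric subvariety of $X$ with the same torus $A$. The fixed points of $T_0$ are the loops with $u\in U\cap G'$. So $X$ and $G'x_0$ have the same series $Z$, and we replace $G$ by $G'$. Now $P$ is a Borel subgroup, and $W$ is the Weyl group of $G$.

**Step 2.** Let $\alpha$ be a simple root, $G_\alpha$ its Levi subgroup, and $X_\alpha=G_\alpha x_0$. We compute the series $Z_\alpha$ of $X_\alpha$.

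The map $gx_0\mapsto g\theta(g)^{-1}$ is finite. So $ut^{-\kappa}x_0$ is regular if and only if $ut^{-2\kappa}\theta(u)^{-1}\in G_\alpha(O)$. Taking classes in $\pi_1(G_\alpha)$ forces $\kappa=k\alpha^*$ with $k\in\mathbb Z$. We may then compute in $SL_2$, with $\theta$ the inverse transpose. The condition is that
$$\begin{pmatrix}t^{-k}+v^2t^k&vt^k\\ vt^k&t^k\end{pmatrix},\qquad v\in F/O,$$
have entries in $O$. This requires $k\ge0$, and says that $vt^k$ is a square root of $-1$ in $O/t^k$. There is one solution for $k=0$, and there are two for each $k\ge1$. Thus
$$Z_\alpha=\frac{1+e^{-\alpha^*}}{1-e^{-\alpha^*}} .$$

**Step 3.** We show that $Z/Z_\alpha$ is invariant under the signed action of $s_\alpha$. Let $U^\alpha\subset U$ be generated by the positive root subgroups other than that of $\alpha$. By Fubini's theorem, $Z$ is the Radon transform on $X_\alpha$ of the $G_\alpha(O)$-invariant function
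$$f_\alpha(y)=\int_{U^\alpha(O)\backslash U^\alpha(F)}1_{X(O)}(vy)\,d\chi(v).$$
If $vy\in X(O)$, then all the $U^\alpha$-invariant functions in $\mathbb C[X]$ are regular at $y$. So the type $\lambda$ of $y$ in $X_\alpha$ satisfies $\langle\sum\chi_i,\lambda\rangle\le0$. Hence $f_\alpha$ has finite support on each line parallel to $\alpha^*$.

Apply Theorem 1.1 to $X_\alpha$, one line at a time. On each line, $Z/Z_\alpha$ is a finite sum invariant under the signed action of $s_\alpha$. The signs for $G$ and $G_\alpha$ agree, since $\langle\delta,\alpha^\vee\rangle=\langle\alpha,\alpha^\vee\rangle$.

**Step 4.** Let $\Pi$ be the product in the theorem. Since $h(\beta)=\langle\delta,\beta^*\rangle$, the signed action of $s_\alpha$ permutes the monomials $(-1)^{h(\beta)}e^{-\beta^*}$ for positive $\beta\ne\alpha$. The factor of $\Pi$ for $\beta=\alpha$ is $Z_\alpha$. So $\Pi/Z_\alpha$ is also finite on each line and invariant under $s_\alpha$.

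It follows that $Z/\Pi$ is invariant under every simple reflection. Its support is therefore a $W$-stable subset of the cone spanned by the negative coroots, and must be $\{0\}$. Its constant term is $1$, so $Z=\Pi$. □

**Proof of Theorem 1.4:** (i) Let $s_V$ be the stalk Euler characteristic of the Satake sheaf. Then
$$T_Vf(x)=\int_{G(F)/G(O)}s_V(g)\,f(g^{-1}x)\,d\chi(g).$$
Represent each $g$ by an element of $P(F)$, and let $\eta$ be the order of its image in $A(F)$.

Euler integration over $U(F)$ is invariant under translations and under conjugation by $L(F)$, because quotients of congruence subgroups of $U(F)$ are affine spaces. Hence the integral of $f(g^{-1}ut^\nu x_0)$ over $u$ is $(Rf)_{\nu-\eta}$.

By [MV], the integral of $s_V$ over the semi-infinite orbit through $t^\kappa$ is $\pm\dim V(\kappa)$. The sign is independent of $\kappa$, since $V$ is irreducible. Therefore
$$R(T_Vf)=\pm\Big(\sum_\kappa\dim V(\kappa)\,e^{\bar\kappa}\Big)Rf .$$
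Take $f=1_{X(O)}$ and apply Theorem 1.1.

(ii) The proof of Proposition 3.3 applies with $\tau$ as a parameter, since all the points $\tau z_i$ lie in $\Delta_0$ for small $\tau$. So the nearby cycles depend only on the type.

Fix $\mu\in\Lambda^+$ and a dominant lift of it. The action (6), together with a rescaling of $\tau$, contracts the whole family for $\nu=\mu$ to $y_\mu$. Hence $(f_1*\dots*f_n)(\mu)$ is the Euler integral over the fiber $\tau=1$.

The analog of (7) has a factor from $Rf_i$ at each $z_i$, and a factor from $Z$ at each remaining zero. These zeros move in a curve of Euler characteristic $1-n$. The integral is therefore the coefficient of $e^\mu$ in
$$\prod_iRf_i\cdot\sum_{k\ge0}\binom{1-n}{k}(Z-1)^k=Z\prod_i(Rf_i/Z).$$

The product $\prod_i(Rf_i/Z)$ is bounded and invariant under the signed action. So it equals $Rf/Z$ for some bounded $f$. By Lemma 5.1,
$$f(\mu)=(Rf)_\mu=(f_1*\dots*f_n)(\mu)$$
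for every $\mu\in\Lambda^+$. □
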